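\documentclass[11pt,fleqn,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\def\tO{\tilde{O}}
\def\tOmega{\tilde{\Omega}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Directed Flow-Cut Gaps via Nested Random Gadgets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{titlepage}
\maketitle
\thispagestyle{empty}

\begin{abstract}
We study the ratio between the minimum multicut and the maximum multicommodity
flow in directed graphs. We construct $n$-vertex instances in which this ratio
is $n^{2/9-o(1)}$, improving the $\tOmega(n^{1/7})$ lower bound of Chuzhoy and
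Khanna \cite{CK09}. The best known upper bound is $n^{1/3+o(1)}$ \cite{BS26}.
Our instances are acyclic, can be taken to be simple with unit capacities, and
give the same gap between sparsest cut and maximum concurrent flow.

The construction nests one small gadget inside itself many times. Each demand
pair has a large number of flow-paths, and the difficulty is to prevent a cut
from using the same edges against many pairs while keeping every path long. We
handle the first requirement by randomizing the \emph{vertices} available to a
pair, and the second by a convex potential whose penalties are matched to the
depth of the nesting.
\end{abstract}
\end{titlepage}

\section{Introduction}

The max-flow min-cut theorem fails when there are several commodities, and the
flow-cut gap measures by how much. It is also the integrality gap of the
standard linear programming (LP) relaxations for multicut and sparsest cut. In
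undirected graphs the worst-case gap is logarithmic \cite{LR99,GVY96}. In
\emph{directed} graphs it is polynomial, with an unknown exponent. We give a new
lower bound on this exponent. We first define the two problems, and discuss what
remains open in Section~\ref{sec:conclusion}.

\subsection{Cut Problems}

Let $G=(V,E)$ be a directed graph with $n$ vertices and capacities
$c:E\to\mathbb R^+$, and let $\cD\subseteq V\times V$ be a set of demand pairs.
A set $C\subseteq E$ \emph{separates} $(s,t)$ if $G\setminus C$ has no path from
$s$ to $t$. The \emph{directed multicut} problem asks for a set $C$ that
separates all pairs in $\cD$ and has minimum capacity $c(C)$. This minimum is at
least the largest total flow that can be sent simultaneously between the pairs.
The ratio of the two quantities is the \emph{flow-cut gap} of the instance.

In the \emph{directed sparsest cut} problem $C$ need not separate every pair,
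and the objective is $c(C)$ divided by the number of pairs it separates. The
corresponding flow problem is \emph{maximum concurrent flow}: find the largest
$\lambda$ such that all pairs can send $\lambda$ units at the same time.

\subsection{Results}

All of our bounds come from a single family of instances
(Section~\ref{sec:instance}). They are compared with earlier work in
Table~\ref{tab:results}.

\paragraph{Multicut.}
Our main result is a flow-cut gap of $n^{2/9}/2^{O(\sqrt{\log n})}$ in directed
acyclic graphs (Section~\ref{sec:gap}). Saks, Samorodnitsky and Zosin
\cite{SSZ04} showed that the gap can be nearly $|\cD|$, but their graphs are
exponentially large. The first polynomial bound in terms of $n$ was the
$\tOmega(n^{1/7})$ of Chuzhoy and Khanna \cite{CK09}, and to our knowledge it has
not been improved since. Bodwin, Hoppenworth and Trabelsi \cite{BHT23} recovered
it by a general reduction from path systems of infinite bridge girth. To reach
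the exponent $2/9$, their reduction would need such a system with $n$ nodes, $n$
paths and size $n^{9/7}$, whereas the known ones have size $n^{7/6}$.

The upper bound has gone from $O(\sqrt{n\log n})$ \cite{CKR05} to $O(\sqrt n)$
\cite{Gup03} and $\tO(n^{11/23})$ \cite{AAC07}, and recently to $n^{1/3+o(1)}$,
due to Bodwin and Samborska \cite{BS26}. The exponent of the directed flow-cut
gap therefore lies in $[2/9,1/3]$. We do not determine it.

\paragraph{Sparsest cut.}
In our instances, the capacity needed to separate $m$ pairs grows linearly with
$m$. Hence the same gap holds between sparsest cut and concurrent flow
(Section~\ref{sec:sparsest}). Here too the previous bound was
$\tOmega(n^{1/7})$ \cite{CK09}.

\paragraph{Unit capacities.}
Both gaps persist in simple graphs in which every edge has capacity $1$
(Section~\ref{sec:unit}).

\begin{table}
\begin{center}
\begin{tabular}{| l || l r | l r |}
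\multicolumn{5}{l}{\bf Lower bounds on directed flow-cut gaps} \\
\hline
Problem & \multicolumn{2}{|c|}{Our Gap} & \multicolumn{2}{|c|}{Previous Gap}
\\ \hline\hline
Multicut & $n^{2/9-o(1)}$ & Thm \ref{thm:multicut}
 & $\tOmega(n^{1/7})$ & \cite{CK09} \\ \hline
Sparsest cut & $n^{2/9-o(1)}$ & Thm \ref{thm:sparsest}
 & $\tOmega(n^{1/7})$ & \cite{CK09} \\ \hline
\end{tabular}
\end{center}
\caption{New and previous lower bounds. For multicut the best upper bound is
$n^{1/3+o(1)}$ \cite{BS26}.}
\label{tab:results}
\end{table}

\subsection{Techniques}

Our use of randomness resembles an idea that Dinitz and Krauthgamer \cite{DK11} used to
round flow-based LPs for directed spanners. They measure a demand pair by the
vertices its flow-paths occupy, and they make random choices at vertices, so
that one choice acts on all the paths through that vertex together. We give
each pair many vertices to work with, and let a few random numbers decide which
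vertices these are.

Concretely, a pair owns a grid with about $q$ columns and $q/2$ rows. A path
moves one column at a time. It can stay in its row for free, or climb one row by
crossing a \emph{child}, which is a resource shared with other pairs. It must
climb to the top, so to separate the pair one must block children in about half
of the columns. Each column is attached to its children with an independent
random offset. The pair has exponentially many paths, but only $q$ random
choices and at most $2^q$ ways of being blocked. A union bound then shows that a
cut can rarely use one child against two pairs. The children are smaller grids
of the same kind, nested to depth $K$, and the gap multiplies to about
$\alpha=q^K$.

Sharing children creates unintended paths, which enter a child from one grid and
leave it into another. Such a path could use the random offsets to gain rows for
free. To prevent this we place the grids in $\ZZ^3$ and give each a direction of
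motion, so that moving in a wrong direction lowers a linear potential. Using
convexity in this way is standard \cite{Hes03,CE06}, and Chuzhoy and Khanna
\cite{CK09} already combined it with a random layered graph. Our savings have
two sources.

The first is that pairs with similar directions travel together for long
stretches, since they share entire subgrids. This is modeled on the shortcut set
lower bounds of Bodwin and Hoppenworth \cite{BH23} and of Vassilevska Williams,
Xu and Xu \cite{VXX24}, whose paths overlap in a similar way. The threshold
function in Section~\ref{sec:moves} is a deterministic version of the one in
\cite{VXX24}. The nesting is what lets us bound cuts despite the overlaps.

The second is that we do not eliminate all unintended paths. A wrong move in a
deeply nested grid gets only a small penalty, from which a path can recover. We
show that recovering never saves length, provided that certain outer grids use
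the same offsets. Small penalties keep the coordinates small. Up to lower order
factors, the instance has $\alpha$ time steps and three coordinates with ranges
$\alpha$, $\alpha^{1/2}$ and $\alpha^2$, which gives $n\approx\alpha^{9/2}$.

\subsection{Concluding Remarks and Future Work}\label{sec:conclusion}

The main open problem is to close the remaining range $[2/9,1/3]$. The analysis
of cuts in Section~\ref{sec:cuts} loses only a constant factor per level of
nesting. The polynomial loss comes from the geometry that keeps paths long, so a
more compact geometry would improve the lower bound.

Our result concerns the LP and does not imply hardness of approximation. Chuzhoy
and Khanna \cite{CK09} also proved almost-polynomial hardness for both problems,
and it would be interesting to know whether nesting can strengthen that result.

\section{Flow-Based LP Relaxation}\label{sec:LP}

Let $\cP$ be the set of all paths in $G$ that lead from $s$ to $t$ for some
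$(s,t)\in\cD$. The maximum multicommodity flow is the value of the following LP.
\begin{equation} \label{LP:flow}
\framebox{ $
\begin{array}{lll}
  \max & \displaystyle \sum_{P\in\cP} f_P \\
  \mathrm{s.t.}
  & \displaystyle \sum_{P\in\cP:\ e\in P} f_P \le c_e & \forall e\in E \\
  & f_P\ge 0 & \forall P\in\cP
\end{array}
$ }
\end{equation}
Its dual is the usual relaxation of multicut.
\begin{equation} \label{LP:cut}
\framebox{ $
\begin{array}{lll}
  \min & \displaystyle \sum_{e\in E} c_e x_e \\
  \mathrm{s.t.}
  & \displaystyle \sum_{e\in P} x_e \ge 1 & \forall P\in\cP \\
  & x_e\ge 0 & \forall e\in E
\end{array}
$ }
\end{equation}
We will bound the flow by showing that all paths are long.

\begin{lemma}\label{lem:LP}
Let $E_0\subseteq E$ be a set of edges of capacity $1$, and suppose that every
$P\in\cP$ contains at least $L$ edges of $E_0$. Then LP~\eqref{LP:flow} has value
at most $|E_0|/L$, and the maximum concurrent flow is at most
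$|E_0|/(L\,|\cD|)$.
\end{lemma}
\begin{proof}
Setting $x_e=1/L$ on $E_0$ and $x_e=0$ elsewhere is feasible for
LP~\eqref{LP:cut}, so the first claim follows from weak duality. A concurrent
flow of value $\lambda$ is a solution to LP~\eqref{LP:flow} of value
$\lambda|\cD|$.
\end{proof}

\section{The Instance}\label{sec:instance}

Let $k$ be a sufficiently large integer, and set
\[
  K=2k,\qquad q=2^k,\qquad h=q/2,\qquad b=q/2^{11}.
\]
The construction has \emph{levels} $0,1,\dots,K$. We call $\{0,\dots,k\}$ the
\emph{lower half} and $\{k+1,\dots,K\}$ the \emph{upper half}. Let
$\Lambda_r=q^k$ for $r$ in the lower half and $\Lambda_r=q^K$ for $r$ in the
upper half. Note that $q^r$ divides $\Lambda_r$.

\subsection{Types and Moves}\label{sec:moves}

Define words by $W_0=0$ and
\[
  W_r \;=\; r\;W_{r-1}\;r\;W_{r-1}\;\cdots\;r\;W_{r-1}\;r ,
\]
with $q$ copies of $W_{r-1}$ and $q+1$ copies of the letter $r$. The letters of
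$W_K$ are called \emph{steps}, and the value of a letter is the level of the
step. The $i$th step leads from \emph{time} $i-1$ to time $i$. The recursion
produces $q^{K-r}$ copies of $W_r$. Each occupies a time interval $I=[I^-,I^+]$,
which we call an \emph{$r$-block}. For $r\ge1$, an $r$-block $I$ has sub-blocks
$I_1,\dots,I_q$ and $q+1$ \emph{own} steps of level $r$. We number these
$0,\dots,q$, so that $I_p$ lies between own steps $p-1$ and $p$.

A \emph{type} is a sequence of digits $j=(j_1,\dots,j_K)\in\{0,\dots,b-1\}^K$.
Its two halves are read as numbers in base $b$:
\[
  a_1(j)=\sum_{r=1}^{k} j_r b^{k-r},\qquad
  a_2(j)=\sum_{r=k+1}^{K} j_r b^{K-r}.
\]
For integers $g\ge1$ and $u\ge0$ let $T_g(u)=\sum_{i=1}^u(2ig-1)$. At a step of
level $r$, type $j$ makes the \emph{move} $v_r(j)\in\ZZ^3$ defined as follows.
Let $v_0(j)=0$, and writing $a_1=a_1(j)$ and $a_2=a_2(j)$, let
\begin{align*}
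  v_r(j)&=\bigl(u,\ 0,\ -2q^kT_g(u)\bigr),
  && g=b^{k-r},\ u=\floor{a_1/g}, && \text{if } 1\le r\le k,\\
  v_r(j)&=\bigl(q^{r-k}a_1,\ u,\ -2q^ra_1^2-2q^KT_g(u)\bigr),
  && g=b^{K-r},\ u=\floor{a_2/g}, && \text{if } k<r\le K.
\end{align*}
In the first line $u$ is the number with digits $j_1,\dots,j_r$, and in the
second it has digits $j_{k+1},\dots,j_r$. Thus $v_r(j)$ depends only on
$j_1,\dots,j_r$. Moreover, its first coordinate depends only on digits in the
lower half, and its second coordinate only on digits in the upper half.

Each type also has a linear \emph{potential} on points $z=(z_1,z_2,z_3)$:
\[
  \phi_j(z)=4q^k a_1(j)\,z_1+4q^K a_2(j)\,z_2+z_3 .
\]
The next lemma says that the potential of a type prefers that type's own moves.

\begin{lemma}\label{lem:loss}
Let $j,j'$ be types and let $\Delta=\phi_j(v_r(j))-\phi_j(v_r(j'))$. Then
$\Delta\ge0$. If $j_i\ne j'_i$ for some $i\le r$, then $\Delta\ge 2q^r$. If
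some such $i$ is in the same half as $r$, then $\Delta\ge2\Lambda_r$.
\end{lemma}
\begin{proof}
For an integer $a\ge0$ we have $2au-T_g(u)=\sum_{i=1}^u\bigl(2(a-ig)+1\bigr)$.
The terms with $i\le\floor{a/g}$ are at least $1$, and the others are at most
$-1$. So this expression is maximized at $u=\floor{a/g}$, and it is smaller by at
least $1$ at every other $u$.

Write $a_1,a_2$ for the numbers of $j$, and $a_1',u'$ for the quantities that
define $v_r(j')$. If $1\le r\le k$ then
$\phi_j(v_r(j'))=2q^k\bigl(2a_1u'-T_g(u')\bigr)$, and all the claims follow. If
$r>k$ then
\[
  \phi_j(v_r(j'))=2q^r\bigl(a_1^2-(a_1-a_1')^2\bigr)
                 +2q^K\bigl(2a_2u'-T_g(u')\bigr).
\]
Both terms are maximized by $j'=j$. A wrong digit in the lower half reduces the
first by at least $2q^r$. A wrong digit among $j_{k+1},\dots,j_r$ reduces the
second by at least $2q^K$.
\end{proof}

Let $\gamma_j(i)\in\ZZ^3$ be the sum of the moves of type $j$ over the first $i$
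steps. The \emph{$j$-height} of a point $z$ at time $i$ is
\[
  \xi_j(i,z)=\phi_j\bigl(z-\gamma_j(i)\bigr).
\]

\begin{lemma}\label{lem:mod}
Fix $i$ and $z$. If $r\le k$ then $\xi_j(i,z)\bmod q^r$ does not depend on $j$.
If $r>k$ then it depends on $j$ only through $a_1(j)$.
\end{lemma}
\begin{proof}
The first two coefficients of $\phi_j$, and the third coordinate of every move,
are multiples of $q^k$. Hence $\xi_j(i,z)\equiv z_3 \pmod{q^k}$. Every term of
$\xi_j(i,z)$ that involves $a_2(j)$ is a multiple of $q^K$.
\end{proof}

\subsection{Gadgets}

An \emph{$r$-gadget} is a triple $A=(I,\pi,z)$, where $I$ is an $r$-block,
$\pi\in\{0,\dots,b-1\}^r$, and $z\in\ZZ^3$ satisfies
\begin{equation}\label{eq:aligned}
  \xi_j(I^-,z)\equiv 0 \pmod{q^r}
\end{equation}
for types $j$ that extend $\pi$. By Lemma~\ref{lem:mod} it does not matter which
such $j$ we use. The \emph{track} of $A$ is
\[
  z_A(i)=z+\gamma_j(i)-\gamma_j(I^-),\qquad i\in I.
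\]
This too is independent of the extension $j$, since all steps in $I$ have level
at most $r$. The $j$-height is constant along the track.

For $r\ge1$, let $\pi^-$ be $\pi$ without its last digit. The \emph{children} of
$A$ are the $(r-1)$-gadgets
\[
  A[p,d]=\bigl(I_p,\ \pi^-,\ z_A(I_p^-)+(0,0,d\,q^{r-1})\bigr),
  \qquad 1\le p\le q,\quad 0\le d<q .
\]
Throughout $I_p$, the track of $A[p,d]$ is the track of $A$ shifted by
$(0,0,dq^{r-1})$.

We use only finitely many gadgets. Let
\[
  Y_1=2Kq^{K+1},\qquad Y_2=2Kq^{k+1},\qquad Y_3=12Kq^{2K+1},\qquad U=Y_1Y_2Y_3 .
\]
Let $\cG_K$ be the set of all $K$-gadgets with
$z\in[0,Y_1)\times[0,Y_2)\times[0,Y_3)$. For $r=K,\dots,1$, let $\cG_{r-1}$ be the
set of all children of gadgets in $\cG_r$. A gadget may be a child of several
others.

\begin{lemma}\label{lem:count}
$|\cG_K|=(b/q)^KU$, and $|\cG_r|\le12\,q^KU\,(b/q^2)^r$ for every $r$.
\end{lemma}
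\begin{proof}
Given $I,\pi,z_1,z_2$, condition \eqref{eq:aligned} confines $z_3$ to one residue
class modulo $q^r$. There is one $K$-block and $q^K$ divides $Y_3$, so the first
claim follows.

We have $a_1,a_2<q^k$, and $T_g(u)\le2q^ku$ for the values used in the moves.
Thus the three coordinates of $v_r(j)$ lie in $[0,q^r]$, $[0,q^{r-k}]$ and
$[-6q^{K+r},0]$. There are at most $2q^{K-r+1}$ steps of level $r$, and therefore
\[
  \gamma_j(i)\in[0,Y_1]\times[0,Y_2]\times[-Y_3,0].
\]
The point of any gadget in $\cG_r$ is obtained from the point of a gadget in
$\cG_K$ by adding some $\gamma_j(i)$ and a vertical shift of at most
$\sum_{r=1}^K(q-1)q^{r-1}<Y_3$. So it lies in
$[0,2Y_1)\times[0,2Y_2)\times[-Y_3,2Y_3)$. This leaves at most $12U/q^r$ points
for each of the $q^{K-r}$ blocks and $b^r$ prefixes.
\end{proof}

\subsection{The Graph}

The graph depends on an \emph{offset} $o(A,p)\in\{0,\dots,h-1\}$ for every
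$A\in\cG_r$ with $r\ge1$ and every $1\le p\le q$. The offsets must satisfy one
condition. For $r>k$, two $r$-gadgets are \emph{twins} if they agree on
\[
  I,\qquad \pi,\qquad z_2,\qquad\text{and}\qquad 4q^ka_1(\pi)\,z_1+z_3 .
\]
Here $a_1(\pi)$ is well defined because $\pi$ contains the whole lower half. We
require that twins have the same offsets. The offsets will be fixed in
Lemma~\ref{lem:offsets}, and Algorithm~\ref{alg:graph} builds the graph from them.

\begin{algorithm}[ht]
\caption{Construction of the instance $(G,c,\cD)$}
\label{alg:graph}
\ForEach{$A\in\cG_0$}{
  Create vertices $s_A,t_A$ and an edge $s_A\to t_A$ of capacity $1$
}
\For{$r\leftarrow1$ \KwTo $K$}{
  \ForEach{$A\in\cG_r$}{
    Create vertices $(A,p,\ell)$ for $0\le p\le q$ and $0\le\ell\le h$\\
    Let $s_A=(A,0,0)$ and $t_A=(A,q,h)$\\
    For $1\le p\le q$ and $0\le\ell\le h$, add the \emph{skip} edge
      $(A,p-1,\ell)\to(A,p,\ell)$\\
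    For $1\le p\le q$ and $0\le\ell<h$, let $B=A[p,\,o(A,p)+\ell]$ and add the
      edges $(A,p-1,\ell)\to s_B$ and $t_B\to(A,p,\ell+1)$\\
    Give all of these edges capacity $c_r=(h/2)^r$
  }
}
Output the graph with $\cD=\{(s_A,t_A):A\in\cG_K\}$
\end{algorithm}

We call $p$ the \emph{column} and $\ell$ the \emph{row} of $(A,p,\ell)$. Each edge
\emph{belongs} to the gadget $A$ for which it was created. The edges that belong
to $0$-gadgets are the \emph{unit edges}, and we write $c_0=1$.

Associate $(A,p,\ell)$ with own step $p$ of the block of $A$, and the two
vertices of a $0$-gadget with the single step of its block. Every edge other than
a unit edge then leads to a later step, so $G$ is acyclic. A gadget has at most
$q^2$ vertices, and by Lemma~\ref{lem:count},
\begin{equation}\label{eq:size}
  |V|\le12q^KU(2+2b)\le q^{K+1}U=48K^3q^{9k+4}=2^{9k^2+O(k)} .
\end{equation}

\section{Integrality Gap for Directed Multicut}\label{sec:gap}

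We show that paths are long for every valid choice of offsets, and then that cuts
are expensive for a random choice.

\subsection{Upper Bound on the Flow}\label{sec:paths}

A \emph{crossing} of an $r$-block $I$ is a path in $G$ from $s_A$ to $t_{A'}$,
where $A$ and $A'$ are $r$-gadgets with block $I$, possibly different ones. The
only edges from a gadget up to the next level leave from its sink. Hence for
$r\ge1$ a crossing visits exactly one vertex $(A_p,p,\ell_p)$ for each own step
$p=0,\dots,q$ of $I$, with $A_0=A$, $A_q=A'$, $\ell_0=0$ and $\ell_q=h$. Between
columns $p-1$ and $p$ it does one of two things.
\begin{enumerate}
\item It takes a skip edge, so $A_p=A_{p-1}$ and $\ell_p=\ell_{p-1}$.
\item It makes a crossing of $I_p$ from the source of $A_{p-1}[p,d_p]$ to the
  sink of $A_p[p,d'_p]$, where
  \begin{equation}\label{eq:d}
    d_p=o(A_{p-1},p)+\ell_{p-1},\qquad d'_p=o(A_p,p)+\ell_p-1 .
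  \end{equation}
\end{enumerate}

Fix a type $j$. For a gadget $A=(I,\pi,z)$ and a time $i\in I$, define the
\emph{height} $H(A,i)=\xi_j(i,z_A(i))$. Define the \emph{drifts} $\eta_1(A,i)$ and
$\eta_2(A,i)$ to be the first two coordinates of $z_A(i)-\gamma_j(i)$. We write
$\eta^{(r)}$ for $\eta_1$ if $r\le k$, and for $\eta_2$ if $r>k$. Call $A$
\emph{faithful} if $\pi$ is a prefix of $j$. For an $r$-gadget $A$, the following
facts come directly from Lemma~\ref{lem:loss} and the definitions.
\begin{itemize}
\item[(F1)] $H(A,\cdot)$ is nonincreasing. If $A$ is faithful, it is constant and
  divisible by $q^r$. Otherwise it drops by at least $2q^r$ at every own step
  of $I$.
\item[(F2)] If $\pi$ agrees with $j$ on all of its digits in the same half as $r$,
  then $\eta^{(r)}(A,\cdot)$ is constant. Otherwise $H(A,\cdot)$ drops by at least
  $2\Lambda_r$ at every own step of $I$.
\item[(F3)] During $I_p$, the child $A[p,d]$ has the same drifts as $A$, and its
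  height is larger by $dq^{r-1}$.
\item[(F4)] No move of level at most $k$ changes the second coordinate. So all
  gadgets met by a crossing of a block of level at most $k$ have the same constant
  drift $\eta_2$.
\end{itemize}

The next lemma shows that a crossing cannot gain height, and that it must be long
if it is to avoid losing height.

\begin{lemma}\label{lem:crossing}
Let $P$ be a crossing of an $r$-block $I$ from $s_A$ to $t_{A'}$, and let
$H^-=H(A,I^-)$ and $H^+=H(A',I^+)$.
\begin{enumerate}
\item[(a)] $\floor{H^+/q^r}\le\floor{H^-/q^r}$.
\item[(b)] If $\floor{H^+/\Lambda_r}=\floor{H^-/\Lambda_r}$, then
  $\eta^{(r)}(A',I^+)=\eta^{(r)}(A,I^-)$.
\item[(c)] If equality holds in (a), then $P$ contains at least $h^r$ unit edges.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $r$. For $r=0$ the crossing is one unit edge, $A=A'$, and
$v_0=0$, so all three claims hold.

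Let $r\ge1$. Let $\alpha_p$ and $\beta_p$ be the heights of $A_p$ just before and
just after own step $p$. If $P$ makes a crossing of $I_p$, then by (F3) that
crossing starts and ends at heights
\[
  e_p=\beta_{p-1}+d_pq^{r-1},\qquad e'_p=\alpha_p+d'_pq^{r-1}.
\]
If $P$ skips $I_p$, put $e_p=\beta_{p-1}$ and $e'_p=\alpha_p$. Finally put
$e_{q+1}=\beta_q$, and consider the sequence
\begin{equation}\label{eq:seq}
  H^-=\alpha_0,\ e_1,\ e'_1,\ \alpha_1,\ e_2,\ e'_2,\ \dots,\ \alpha_q,\
  e_{q+1}=H^+ .
\end{equation}

\paragraph{Part (a):}
We claim that $\floor{\cdot/q^r}$ is nonincreasing along \eqref{eq:seq}. There are
three kinds of consecutive terms.

From $e_p$ to $e'_p$: for a skip, $e'_p\le e_p$ by (F1). For a crossing of $I_p$,
induction gives $\floor{e'_p/q^{r-1}}\le\floor{e_p/q^{r-1}}$, which implies the
same inequality for $q^r$.

From $e'_p$ to $\alpha_p$: we have $\alpha_p\le e'_p$, since $d'_p\ge0$.

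From $\alpha_p$ to $e_{p+1}$: we have $\beta_p\le e_{p+1}<\beta_p+q^r$. If $A_p$ is
faithful, then $\beta_p=\alpha_p$ is a multiple of $q^r$ and the value of
$\floor{\cdot/q^r}$ is unchanged. Otherwise $e_{p+1}<\alpha_p-q^r$ by (F1), and the
value strictly decreases.

\paragraph{Part (b):}
Since $q^r$ divides $\Lambda_r$, the value $\floor{\cdot/\Lambda_r}$ is also
nonincreasing along \eqref{eq:seq}, and by assumption it is constant. Suppose some
$A_p$ had a wrong digit in the same half as $r$. Then (F2) would give
\[
  e_{p+1}<\alpha_p-2\Lambda_r+q^r\le\alpha_p-\Lambda_r,
\]
a contradiction. So $\eta^{(r)}$ is constant along the track of each $A_p$.

Next we compare $A_{p-1}$ with $A_p$. After a skip they are the same gadget. After
a crossing of $I_p$, by (F3) it is enough to show that this crossing preserves
$\eta^{(r)}$. If $r=k+1$ this is (F4). Otherwise $r-1$ and $r$ are in the same
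half, and it follows by induction from
$\floor{e_p/\Lambda_r}=\floor{e'_p/\Lambda_r}$. Hence $A_0,\dots,A_q$ all have the
same constant drift $\eta^{(r)}$, which proves (b).

\paragraph{Part (c):}
Now $\floor{\cdot/q^r}$ is constant along \eqref{eq:seq}. By the proof of (a),
every $A_p$ is faithful. Their heights are multiples of $q^r$ with the same
quotient, so they are all equal. The assumption of (b) also holds, so the $A_p$
have the same drift $\eta^{(r)}$.

Compare these gadgets at time $I^-$. If $r\le k$, they agree on $z_1$, on $z_2$ by
(F4), and on $\phi_j(z)$, so they are all the same gadget. If $r>k$, they agree on
$z_2$ and on $\phi_j(z)$, so they are twins. In both cases they have the same
offsets. Whenever $P$ crosses $I_p$, equation \eqref{eq:d} therefore gives
\[
  e'_p-e_p=(\ell_p-\ell_{p-1}-1)\,q^{r-1}.
\]
By (a) for the crossing of $I_p$, we get $\ell_p\le\ell_{p-1}+1$. If
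$\ell_p=\ell_{p-1}+1$ then $e'_p=e_p$, and by (c) that crossing contains at least
$h^{r-1}$ unit edges. Skips do not change the row, and the row goes from $0$ to
$h$. So there are at least $h$ such crossings, and they lie in different
sub-blocks.
\end{proof}

\begin{lemma}\label{lem:long}
For every $(s,t)\in\cD$, every path from $s$ to $t$ contains at least $h^K$ unit
edges.
\end{lemma}
\begin{proof}
Such a path is a crossing from $s_A$ to $t_A$ for some $A=(I,\pi,z)\in\cG_K$. Take
$j=\pi$. Then $A$ is faithful, so $H^+=H^-$ and Lemma~\ref{lem:crossing}(c)
applies.
\end{proof}

\subsection{Lower Bound on the Cut}\label{sec:cuts}

A \emph{pattern} is a string $\omega\in\{0,1\}^q$ with fewer than $h$ ones. It
records an attempt to climb a gadget, with a one for each column where the attempt
succeeds. A pattern has more than $h$ zeros. For each of the first $h$ positions
$p$ with $\omega_p=0$, we say that $\omega$ \emph{selects} from a gadget $A$ the
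child
\[
  A\bigl[p,\ o(A,p)+\omega_1+\dots+\omega_{p-1}\bigr].
\]
We want offsets for which different gadgets select mostly different children,
whatever the patterns are.

\begin{lemma}\label{lem:offsets}
There are offsets, equal on twins, with the following property. For every $r\ge1$,
every $\cA\subseteq\cG_r$, and every assignment of patterns to the gadgets in
$\cA$, at least $|\cA|h/2$ distinct children are selected.
\end{lemma}
\begin{proof}
The sets $\cG_r$ do not depend on the offsets, so we can treat each $r$ separately.
Choose the level-$r$ offsets uniformly and independently, except that twins share
theirs.

We first deal with this sharing. For $r\le k$, put all of $\cG_r$ in one
\emph{class}. For $r>k$, classify a gadget $(I,\pi,z)$ by the number $a_1(\pi)$ and
the first coordinate of $z-\gamma_j(I^-)$, where $j$ extends $\pi$. The first
coordinate of $\gamma_j$ depends only on $a_1(j)$, and children have level at least
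$k$. So both quantities are defined for the children too, and are inherited by
them. Thus gadgets in different classes have no common child, and it suffices to
prove the property for sets $\cA$ inside one class. Twins in the same class agree
on $z_1$ and hence coincide. So the offsets within a class are independent.

Next, fix $A=(I,\pi,z)$ and a column $p$. We claim that at most $b$ gadgets have a
child of the form $A[p,d]$. Suppose $A[p,d]=A'[p',d']$. Then $A'$ has block $I$ and
$p'=p$, and the prefixes of $A$ and $A'$ differ at most in the last digit. At time
$I_p^-$ the two tracks differ by $(0,0,(d-d')q^{r-1})$. By Lemma~\ref{lem:mod}, the
two prefixes define the same height modulo $q^r$, and by \eqref{eq:aligned} both
tracks have height $0$ modulo $q^r$. Hence $d=d'$ and the tracks meet at time
$I_p^-$. So $A'$ is determined by its last digit, proving the claim.

Now fix $m$ gadgets in one class and a pattern for each. They make $mh$ selections,
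which use $mh$ independent offsets. Reveal these offsets one at a time. Given the
past, the current selection is uniform over $h$ children in one column. By the
claim, at most $b$ of these children were selected earlier, since a gadget selects
at most one child per column. So the selection is a repeat with conditional
probability at most $b/h=2^{-10}$. The probability of at least $mh/2$ repeats is
therefore at most
\[
  2^{mh}\cdot\bigl(2^{-10}\bigr)^{mh/2}=2^{-4mh}.
\]
By Lemma~\ref{lem:count}, $|\cG_r|\le2^{O(k^2)}\le2^h$ for large $k$. So there are
at most $(2^h\cdot2^q)^m=2^{3mh}$ ways to choose the gadgets and their patterns. The
total failure probability is at most $\sum_{m\ge1}2^{-mh}<1$.
\end{proof}

From now on $G$ is built with these offsets.

\begin{lemma}\label{lem:cut}
If $C\subseteq E$ separates $m$ pairs of $\cD$, then $c(C)\ge m\,(h/2)^K$.
\end{lemma}
\begin{proof}
Let $Z_r$ be the set of gadgets $A\in\cG_r$ for which $C$ separates $(s_A,t_A)$, so
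$|Z_K|=m$. Let $D_r$ be the set of gadgets in $\cG_r$ to which some edge of $C$
belongs. Then $Z_0=D_0$ and $c(C)\ge\sum_rc_r|D_r|$.

Consider $A\in Z_r\setminus D_r$ with $r\ge1$. We walk from $s_A$ in $G\setminus C$.
At a vertex $(A,p-1,\ell)$ with $\ell<h$, look at the child $B=A[p,o(A,p)+\ell]$. If
$B\notin Z_{r-1}$, pass through $s_B$ and $t_B$ to $(A,p,\ell+1)$ and set
$\omega_p=1$. Otherwise take the skip edge and set $\omega_p=0$. The walk never
reaches row $h$, since from there skip edges lead to $t_A$. So $\omega$ is a
pattern, and every child it selects is in $Z_{r-1}$.

Lemma~\ref{lem:offsets} now gives $|Z_{r-1}|\ge(h/2)\,|Z_r\setminus D_r|$. Since
$c_r=(h/2)\,c_{r-1}$, we obtain
\[
  c_r|Z_r|\le c_r|D_r|+c_{r-1}|Z_{r-1}| .
\]
Summing over $r=1,\dots,K$ yields $c_K|Z_K|\le\sum_{r=0}^Kc_r|D_r|\le c(C)$.
\end{proof}

\begin{theorem}\label{thm:multicut}
For every sufficiently large $n$ there is an $n$-vertex directed acyclic instance
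in which the minimum multicut is at least $n^{2/9}/2^{O(\sqrt{\log n})}$ times the
maximum multicommodity flow.
\end{theorem}
\begin{proof}
Every pair is connected in $G$, by Lemma~\ref{lem:cut} with $C=\emptyset$. The same
lemma shows that every multicut has capacity at least $|\cG_K|(h/2)^K$. By
Lemmas~\ref{lem:LP} and~\ref{lem:long}, the flow is at most $|\cG_0|/h^K$. Using
Lemma~\ref{lem:count}, the ratio is at least
\begin{equation}\label{eq:ratio}
  \frac{|\cG_K|\,(h/2)^K\,h^K}{|\cG_0|}
  \ \ge\ \frac1{12}\Bigl(\frac{b\,h^2}{2q^2}\Bigr)^{K}
  =\frac1{12}\Bigl(\frac b8\Bigr)^{2k}
  =2^{2k^2-O(k)} .
\end{equation}
Given $n$, choose the largest $k$ for which the bound in \eqref{eq:size} is at most
$n$, and pad the graph with isolated vertices. Then $\log_2n=9k^2+O(k)$, so
\eqref{eq:ratio} is $n^{2/9}/2^{O(\sqrt{\log n})}$.
\end{proof}

\subsection{Extension to Sparsest Cut}\label{sec:sparsest}

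Lemma~\ref{lem:cut} applies to cuts that separate any number of pairs, so nothing
in the instance has to change.

\begin{theorem}\label{thm:sparsest}
In the instances of Theorem~\ref{thm:multicut}, the value of the sparsest cut is at
least $n^{2/9}/2^{O(\sqrt{\log n})}$ times the maximum concurrent flow.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:cut}, the sparsest cut has value at least $(h/2)^K$. By
Lemmas~\ref{lem:LP} and~\ref{lem:long}, the concurrent flow is at most
$|\cG_0|/(h^K|\cG_K|)$. The ratio is the left-hand side of \eqref{eq:ratio}.
\end{proof}

\subsection{Extension to Unit Capacities}\label{sec:unit}

Edges of higher level have larger capacity, but there are correspondingly fewer of
them. This lets us remove the capacities at little cost.

\begin{theorem}\label{thm:unit}
The gaps of Theorems~\ref{thm:multicut} and~\ref{thm:sparsest} also hold in simple
directed acyclic graphs in which every edge has capacity $1$.
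\end{theorem}
\begin{proof}
For $r\ge1$, replace each edge that belongs to an $r$-gadget by $c_r$ two-edge paths
of capacity $1$, each through a new vertex. The resulting graph is simple and
acyclic. Every path between a demand pair still contains $h^K$ of the original unit
edges. Destroying all the paths that replace an edge takes at least $c_r$ deletions,
so Lemma~\ref{lem:cut} continues to hold.

At most $3q^2$ edges belong to a gadget. By Lemma~\ref{lem:count}, the number of new
vertices is at most
\[
  \sum_{r\ge1}3q^2c_r|\cG_r|
  \le36\,q^{K+2}U\sum_{r\ge1}\Bigl(\frac{b}{4q}\Bigr)^r
  \le36\,q^{K+2}U .
\]
The graph thus still has at most $2^{9k^2+O(k)}$ vertices, and we finish as in
Theorem~\ref{thm:multicut}.
\end{proof}

\end{document}
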